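# The Onsager exponent for continuous solutions to a scalar balance law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a continuous distributional solution of $\partial_tu+\operatorname{div}_xf(u)=\mathfrak g$ in $d$ space dimensions, with bounded source. For $d=1$ it is known that $u$ satisfies all entropy equalities. We determine the Hölder regularity needed for this conclusion when $f$ ranges in $C^s$, $1\le s\le3$, and $d>s$: the threshold is exactly $1/(1+s)$. At this exponent entropy is conserved, in every dimension. Below it, for a suitable flux, there are nonconstant solutions with constant initial datum and no source. In particular the threshold is $1/3$ for $C^2$ fluxes in three space dimensions.

**Keywords:** balance laws, continuous solutions, Onsager exponent, convex integration.

**MSC (2020):** 35L65, 35D30, 35A02.

## 1. Introduction and statements of the main results

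The object of this paper is the equation
$$\partial_tu+\operatorname{div}_xf(u)=\mathfrak g,\tag{1.1}$$
with flux $f:\mathbb R\to\mathbb R^d$, locally bounded source $\mathfrak g$, and a continuous scalar unknown $u(t,x)$. A classical solution also satisfies
$$\partial_t\eta(u)+\operatorname{div}_xQ(u)=\eta'(u)\,\mathfrak g\qquad\text{whenever }\eta\in C^1,\ Q'=\eta'f'.\tag{1.2}$$
How much regularity does a distributional solution need in order to satisfy (1.2)?

For $d=1$ continuity is enough. This goes back to Dafermos [8]. Alberti, Bianchini and Caravenna [1, 2] proved it for all $C^2$ fluxes and bounded sources, together with the equivalence of the Eulerian and Lagrangian formulations. In several dimensions, continuous *entropy* solutions of conservation laws are known not to dissipate [4, 19], while the regularity theory of [3] takes (1.2) as a hypothesis.

For the incompressible Euler equations the corresponding question is Onsager's conjecture. There the threshold is the Hölder exponent $1/3$, by the commutator estimate of Constantin, E and Titi [7] and the construction of Isett [13], which builds on [9]. The commutator estimate extends to general conservation laws. It gives conservation above $1/3$ for $C^2$ fluxes [12], and above $1/(1+s)$ for $C^s$ fluxes with $1<s<2$ [10]. Shocks show that these exponents are optimal in the Besov scale, but they give no information in the Hölder scale, as the case $d=1$ demonstrates. Convex integration has also produced nonunique continuous solutions of certain one-dimensional systems [6].

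We prove both halves of an Onsager theorem for the scalar equation (1.1).

- **§ 3.** If $f\in C^s$ with $1\le s\le 3$, every solution of class $C^{1/(1+s)}$ satisfies (1.2). *The critical exponent is included*, and for $s>2$ it lies below the commutator exponent $1/3$.
- **§§ 4–6.** If $d>s$, *this exponent cannot be lowered*. There is a $C^s$ flux for which uniqueness fails, from a constant initial datum, in every $C^\alpha$ with $\alpha<1/(1+s)$.

Precise statements are given in § 2, and their scope is discussed in § 7.

## 2. Description of the setting and of the statements

We write $f\in C^s$ if $f$ has $\lfloor s\rfloor$ continuous derivatives and, when $s\notin\mathbb N$, the last one is locally Hölder continuous with exponent $s-\lfloor s\rfloor$. Hölder regularity of solutions refers to the variable $X=(t,x)\in\mathbb R^{1+d}$.

### Two interpretations of the equation

**2.1. Definition.** A continuous function $u$ on an open subset of $\mathbb R^{1+d}$ is an *Eulerian solution* if it satisfies (1.1) in the sense of distributions. It is an *iso-entropy solution* if it satisfies all the equations (1.2) in the sense of distributions.

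### The positive statement

**2.2. Theorem.** *Let $d\ge1$, $1\le s\le3$, $f\in C^s$ and $\mathfrak g\in L^\infty_{\rm loc}$. Every Eulerian solution in $C^{1/(1+s)}_{\rm loc}$ is an iso-entropy solution.*

No convexity or nonlinearity of the flux is assumed.

### Counterexamples

**2.3. Theorem.** *Let $s\ge1$ and $d>s$. There exists $f\in C^s(\mathbb R;\mathbb R^d)$ with the following property. For every $0<\alpha<1/(1+s)$, equation (1.1) with $\mathfrak g=0$ has a bounded, nonconstant Eulerian solution $u\in C^\alpha(\mathbb R^{1+d})$ which equals a constant for $|t|\ge1$.*

**2.4. Corollary.** *Let $1\le s\le3$, $d>s$, $0<\alpha<1$ and $\mathfrak g=0$. The following are equivalent.*

1. *$\alpha\ge1/(1+s)$.*
2. *For every $f\in C^s$, all Eulerian solutions of class $C^\alpha$ are iso-entropy solutions.*
3. *For every $f\in C^s$, bounded Eulerian solutions in $C^\alpha([0,T]\times\mathbb R^d)$ are determined by their initial data.*

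Indeed, (1)⇒(2) is Theorem 2.2, (2)⇒(3) is Kruzhkov's uniqueness theorem for bounded entropy solutions [16], and (3)⇒(1) follows from Theorem 2.3.

The proofs use several ideas from elsewhere. In § 3 we work with the kinetic formulation [17] and with the quantity $\chi(1-\chi)$ of Perthame [18]. The counterexample is a Nash-type iteration. It uses loops with prescribed average as in Gromov [11], a finite Picard iteration in the spirit of Källén [14], and repeated integration by parts to move errors into a chosen direction, as in Cao, Hirsch and Inauen [5].

## 3. Entropy conservation at the critical exponent

In this section we prove Theorem 2.2. Set $F(v)=(v,f(v))$, so that $\operatorname{div}F(u)=\mathfrak g$. The statement is local. After a dilation we may assume that $u$ and $\mathfrak g$ are bounded on a ball $B$ and that
$$|u(X)-u(Y)|\le|X-Y|^{1/(1+s)}.\tag{3.1}$$
Let $B_\delta$ be the set of points of $B$ at distance more than $\delta$ from $\partial B$.

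Put $a=F'$. Put $b=F''$ if $s>2$, and $b=0$ if $s\le2$. For $v,h$ in bounded sets,
$$\begin{aligned}&\big|F(v+h)-F(v)-ha(v)-\tfrac12h^2b(v)\big|+|h|\,|a(v+h)-a(v)-hb(v)|\\&\qquad+h^2|b(v+h)-b(v)|\le C|h|^s.\end{aligned}\tag{3.2}$$

We first show that $u$ is more regular in the directions $a(u)$ and $b(u)$ than (3.1) indicates. This rests on an estimate for approximate solutions of the one-dimensional Burgers equation.

**3.1. Lemma.** *For every $T\ge2$ there is $A\ge T$ with the following property. Suppose $w,R\in C^1([-A,A]^2)$ satisfy*
$$\partial_tw+\partial_x(w^2/2+R)=e,\qquad0\le R\le\tfrac12,\qquad|e|\le\tfrac1{2A},$$
$$|w(0,0)|\le1,\qquad|w(t,x)|\le7\cdot3^{|t|}+2|x|,\qquad|w(t,x)-w(t,x')|\le4\ \text{ if }|x-x'|\le1.$$
*Then $|w|\le C\log T$ on $[-T,T]^2$, where $C$ is an absolute constant.*

**Proof.** The potential
$$\Psi(t,x)=\int_0^xw(t,y)\,dy-\int_0^t(w^2/2+R)(t',0)\,dt'$$
satisfies $\Psi_x=w$ and $|\Psi_t+\Psi_x^2/2|\le1$.

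Let $|t|\le T$, $|x|\le T^2$ and $0<h\le T^2$. Follow the integral curve of $(1,w)$ from $(t,x)$ to a point $(t+h,y)$. By the growth bound it stays in $[-A,A]^2$, if $A$ is large in terms of $T$. Along this curve $\Psi$ grows at rate at least $w^2/2-1$. Along a segment of velocity $c$ it grows at rate at most $c^2/2+1$. Hence
$$\Psi(t+h,y)-\Psi(t,x)\ge\frac{(y-x)^2}{2h}-h,\qquad\Psi(t+h,y)-\Psi(t,x\pm h)\le\frac{(y-x\mp h)^2}{2h}+h.$$
It follows that $\Psi(t,x+h)+\Psi(t,x-h)-2\Psi(t,x)\ge-5h$. The same argument applied to $-\Psi(-t,x)$ gives the upper bound $5h$.

Thus the averages of $w(t,\cdot)$ on the two halves of a subinterval of $[-T^2,T^2]$ differ by at most $5$. Let $\mu(t)$ be the average on the whole interval. Bisecting down to length at most $1$, we get $|w(t,x)-\mu(t)|\le C\log T$ for $|x|\le T^2$. In particular $|\mu(0)|\le C\log T$, and the equation gives
$$|\mu'|\le C(|\mu|+\log T)\,T^{-2}\log T+T^{-1}.$$
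Gronwall's lemma concludes the proof. ∎

We say that $\mathsf P(\delta,\tau)$ holds if
$$\big|u\big(X+t\delta\,a(u(X))+x\delta^2b(u(X))\big)-u(X)\big|\le\delta\qquad\text{for all }X\in B_\delta,\ t,x\in[-\tau,\tau].$$

**3.2. Lemma.** *There is $c_1>0$ such that $\mathsf P(\delta,c_1\delta)$ holds for all $0<\delta\le c_1$.*

**Proof.** We claim that, for a large absolute constant $K$ and a small $c_1$,
$$\delta\le c_1,\quad\tau\le c_1\delta,\quad\mathsf P(\delta,\tau)\qquad\Longrightarrow\qquad\mathsf P(K\delta,K^4\tau).\tag{3.3}$$
Let $A$ be given by Lemma 3.1 for $T=K^6$. Fix $X_0\in B_{K\delta}$, let $v=u(X_0)$, and for $z\in\mathbb R^{1+d}$ with $|z|\le1$ set
$$w_z(t,x)=\delta^{-1}\Big[u\big(X_0+\tau t\delta\,a(v)+\tau x\delta^2b(v)+\delta^{1+s}z\big)-v\Big].$$
By (3.1), $|w_z-w_0|\le1$. All the points used below lie in $B_\delta$ if $c_1$ is small.

*1: A rough bound.* Let $\Lambda\ge1$, and suppose that $\omega=w_0(t,x)$ satisfies $|\omega|\le\Lambda$. By (3.2),
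$$\delta a(v+\delta\omega)=\delta a(v)+\delta^2\omega b(v)+O_\Lambda(\delta^s),\qquad\delta^2b(v+\delta\omega)=\delta^2b(v)+O_\Lambda(\delta^s).$$
Recall that $\tau\delta^s\le c_1\delta^{1+s}$. If $c_1$ is small in terms of $\Lambda$, then $\mathsf P(\delta,\tau)$ and (3.1) yield
$$|w_0(t+t',x+\omega t'+x')-\omega|\le2\qquad\text{for }|t'|,|x'|\le1.$$
One step in $t$, followed by at most $|\omega|+1$ steps in $x$, gives $|w_0(t+t',x)|\le3|\omega|+4$. Take $\Lambda$ large in terms of $A$ and start from $w_0(0,0)=0$. By induction,
$$|w_0(t,x)|\le6\cdot3^{|t|}+2|x|\qquad\text{on }[-A,A]^2.$$

*2: Reduction to one dimension.* Let $w$ and $2R$ be the mean and the variance of $w_z$ with respect to a smooth probability density supported in $\{|z|\le 1\}$. Mollify (1.1) at scale $\delta^{1+s}$ and expand $F(u)$ around $v$ by (3.2). This gives
$$\partial_tw+\partial_x(w^2/2+R)=e,\qquad|e|\le\tau\big(\|\mathfrak g\|_\infty+C_A\,\delta^s\delta^{-1-s}\big)\le C_A'c_1.$$
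For small $c_1$ all hypotheses of Lemma 3.1 hold. Therefore $|w_0|\le1+C\log K^6\le K$ on $[-K^6,K^6]^2$, provided $K$ is large. This proves (3.3).

*3: Conclusion.* By (3.1), $\mathsf P(\delta,c_0\delta^s)$ holds for all $\delta\le1$ and some $c_0\le c_1$. Start at the amplitude $K^{-n}\delta$ and apply (3.3) $n$ times, decreasing $\tau$ whenever necessary. We obtain $\mathsf P(\delta,\tau)$ with
$$\tau=\min\{c_0K^{(4-s)n}\delta^s,\ c_1\delta\}.$$
It suffices to take $n$ large. ∎

We now introduce mollifiers adapted to a level $v$. Fix $L\ge1$ and a small $c_L>0$. Take a smooth probability density whose support is the closed unit ball of $\mathbb R\times\mathbb R\times\mathbb R^{1+d}$, and let $\rho_{v,\delta}$ be its image under
$$(t,x,z)\mapsto c_L\big(t\delta^2a(v)+x\delta^3b(v)+\delta^{1+s}z\big).$$
This is a smooth density with convex symmetric support. For small $\delta$ it has the following properties.

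- **(a)** If $X\in B_{2\delta}$ and the set $X+\operatorname{supp}\rho_{v,\delta}$ contains a point where $|u-v|\le2L\delta$, then $u$ oscillates by at most $\delta$ on this set.
- **(b)** $\|V\cdot\nabla\rho_{v,\delta}\|_{L^1}\le C_L/\delta$ if $V=\delta a(v)$, or $V=\delta^2b(v)$, or $|V|\le\delta^s$.
- **(c)** If $|v_i-v|\le2L\delta$ and $|v_1-v_2|\le\sigma\delta$, then $\|(a(v_1)-a(v_2))\cdot\nabla\rho_{v,\delta}\|_{L^1}\le\epsilon_L(\sigma)\delta^{-2}$. Here $\epsilon_L(\sigma)\to0$ as $\sigma\to0$, independently of $\delta$.

For (a), use (3.2) to express $a(v),b(v)$ through their values at the given point, then apply Lemma 3.2 and (3.1) with $\delta/4$. Property (b) follows from the definition. Property (c) follows from (b) and (3.2), or from the uniform continuity of $a$ if $s=1$.

Let $\chi(X,v)=\mathbf 1_{\{u(X)>v\}}$, and let $\nu=-\partial_v\chi$ be the Dirac mass at $v=u(X)$.

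**3.3. Lemma.** *There is $h\in L^\infty(B)$ such that*
$$a(v)\cdot\nabla\chi=\mathfrak g\nu-\partial_v(h\nu).\tag{3.4}$$

**Proof.** Set $E_v=\chi(\cdot,v)(F(u)-F(v))$ and $m_v=\operatorname{div}E_v-\mathfrak g\chi(\cdot,v)$. Since $u$ is continuous, the distribution $m_v$ is supported in $\{u=v\}$.

Take $L=1$ and $\zeta=\mathbf 1_{\{|u-v|\le2\delta\}}*\rho_{v,\delta}$. By (a), $\zeta=1$ near $\{u=v\}$ and $\zeta=0$ where $|u-v|>3\delta$. By (b) and (3.2), $|E_v\cdot\nabla\zeta|\le C/\delta$. Hence, for $\varphi\in C_c^\infty(B\times\mathbb R)$ and small $\delta$,
$$|\langle m_v,\varphi(\cdot,v)\rangle|=|\langle m_v,\zeta\varphi(\cdot,v)\rangle|\le C\int_{\{|u-v|\le3\delta\}}\big(\delta^{-1}|\varphi|+\delta|\nabla\varphi|\big)\,dX.$$
Integrating in $v$ and letting $\delta\to0$ gives $|\langle m,\varphi\rangle|\le C\int|\varphi(X,u(X))|\,dX$. By duality, $m=h\nu$ with $h\in L^\infty$. Finally, $\partial_vm=-a\cdot\nabla\chi+\mathfrak g\nu$. ∎

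**Proof of Theorem 2.2.** We show that $h=0$. Then (1.2) follows by testing (3.4) with $\eta'(v)$.

Fix a large $L$ and $\sigma\in(0,1)$. Let $v_j=jL\delta$. Let $\psi_j(v)$ be a smooth partition of unity, with $\psi_j$ supported in $\{|v-v_j|\le L\delta\}$ and $|\psi_j'|\le C/(L\delta)$. On other functions, a subscript $j$ denotes convolution with $\rho_{v_j,\delta}$ in $X$ and with a standard mollifier of radius $\sigma\delta$ in $v$. By (3.4) and (c), for $v\in\operatorname{supp}\psi_j$,
$$a(v)\cdot\nabla\chi_j=(\mathfrak g\nu)_j-\partial_v(h\nu)_j+r_j,\qquad|r_j|\le\epsilon_L(\sigma)\delta^{-2},$$
where $r_j$ is the commutator. By (a), for such $v$ the functions $r_j$, $\nu_j$ and $\chi_j(1-\chi_j)$ vanish unless $|v-u(X)|\le2\delta$.

Let $B'\Subset B$ be open and $\varphi\in C_c^1(B')$. Multiply the equation by $\delta\varphi\psi_j(1-2\chi_j)$, integrate, and sum over $j$. After integration by parts, the left side and the source term tend to zero with $\delta$. The terms containing $r_j$ or $\psi_j'$ contribute at most $C(\epsilon_L(\sigma)+L^{-1})\|\varphi\|_{L^1}$. Therefore
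$$\limsup_{\delta\to0}\Big|\delta\sum_j\iint\varphi\,\psi_j\,(h\nu)_j\,\nu_j\,dv\,dX\Big|\le C\big(\epsilon_L(\sigma)+L^{-1}\big)\|\varphi\|_{L^1}.\tag{3.5}$$

We may replace $(h\nu)_j$ by $h\nu_j$ in (3.5). Indeed $\delta\nu_j\le C/\sigma$, so the error is at most $C_\varphi/\sigma$ times
$$\sum_j\int_{B'\cap\{|u-v_j|\le(L+2)\delta\}}\int\rho_{v_j,\delta}(Z)\,|h(X-Z)-h(X)|\,dZ\,dX.$$
By (a), both $X$ and $X-Z$ lie in the sets $\{|u-v_j|\le(L+3)\delta\}$, which have bounded overlap. So this sum is at most $C\|h\|_{L^1}$. It tends to zero when $h$ is continuous, and hence for every $h\in L^1$.

The quantity in (3.5) has thus become $\int\varphi hD_\delta\,dX$, where
$$D_\delta=\delta\sum_j\int\psi_j\nu_j^2\,dv\le C/\sigma.$$
Given $X$, choose $j$ with $\psi_j(u(X))\ge1/2$. Then $\nu_j(X,\cdot)$ is a probability density on $\{|v-u(X)|\le2\delta\}$, and $\psi_j\ge1/4$ on this interval because $L$ is large. The Cauchy–Schwarz inequality gives $D_\delta\ge1/16$.

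Passing to a weak* limit of $D_\delta$, we conclude that $|h|\le16C(\epsilon_L(\sigma)+L^{-1})$ almost everywhere in $B'$. Let $\sigma\to0$, and then $L\to\infty$. ∎

## 4. Failure of uniqueness below the critical exponent

A solution with $\mathfrak g=0$ is a divergence-free field with values in the curve $F(\mathbb R)$. We build the curve and the field together. Here is an outline.

1. At each stage we have a smooth curve and a smooth divergence-free field with values in a thin tube close to it.
2. We add to the curve oscillations of length $\delta$ and height $\delta^s$. They are arranged so that the new curve is covered by overlapping arcs, each contained in a hyperplane.
3. A first wave moves the values of the field, up to a negligible error, onto averages of loops lying in these arcs.
4. A second wave runs along the loops and oscillates in the direction normal to the hyperplane. It is switched off where the hyperplane changes.
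5. The next stage has $\delta$ smaller by a factor $M$. The first wave costs an arbitrarily small power of $M$ in the gradient, and the second costs about $M^s$. This produces the exponent $1/(1+s)$.

*1: Setting up the parameters.* Fix an integer $m\ge1$ and, until the last step of this section, a number $s\in(m,m+1)$. Fix $0<\kappa<m+1-s$ and an integer $\ell\ge1+s/\kappa$. For a large $M$ set
$$\varepsilon=M^{-\kappa},\qquad\Delta=\operatorname{diag}(M,M^2,\dots,M^m,M^s,M^s).$$
Note that $\varepsilon^\ell\le\varepsilon M^{-s}$. We work in $\mathbb R^N=\mathbb R^m\times\mathbb R^2$, so that $d=m+1$. Components carry upper indices, $X^1=t$, and $e_1,e_2$ is the basis of the factor $\mathbb R^2$.

A large multiple $P$ of $m+1$ and a small $\rho>0$, depending only on $m$, are fixed in Lemma 5.2. Put
$$p(\theta)=\Big(\theta,\frac{\theta^2}{2!},\dots,\frac{\theta^m}{m!}\Big),\qquad b_k=\frac1P\int_{-P/2}^{P/2}\frac{\tau^k}{k!}\,d\tau,$$
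so that $b_0=1$ and $b_1=0$. For $g:\mathbb R\to\mathbb R^2$ define
$$\gamma_g=(p,g),\qquad\Gamma_g=\sum_{k=0}^mb_k\gamma_g^{(k)},\qquad A_g=\big(\gamma_g'\,|\cdots|\,\gamma_g^{(m)}\,|\,e_1\,|\,e_2\big),$$
$$y_g(V)=A_g(V^1)^{-1}\big(V-\Gamma_g(V^1)\big).$$
The matrix $A_g$ is lower triangular with unit diagonal. Moreover $\Gamma_g^1(\theta)=\theta$ and $y_g^1=0$.

**4.1. Definition.** Smooth maps $g:\mathbb R\to\mathbb R^2$ and $U:\mathbb R^N\to\mathbb R^N$ form a *subsolution of frequency $\omega$ and duration $T$* if:

- **(S1)** $|g^{(k)}|\le\varepsilon(k!)^2$ for all $k>m$.
- **(S2)** $\operatorname{div}U=0$ and $|y_g(U)|<\rho$ everywhere, and $U=\Gamma_g(0)$ for $|t|\ge T$.
- **(S3)** For every $X_0$, with $A=A_g(U^1(X_0))$, the $k$-th derivative of $Z\mapsto A^{-1}U(X_0+AZ/\omega)$ at $Z=0$ has norm at most $(k!)^2$, for all $k\ge1$.

The following statement is proved in § 5.

**4.2. Proposition.** *Let $M$ be large in terms of $s,\kappa$. For every subsolution $(g,U)$ of frequency $\omega$ and duration $T$ there are $\tilde g,\tilde U$ with*
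$$\|\tilde g-g\|_{C^{m+1}(\mathbb R)}+\|\tilde U^1-U^1\|_\infty\le C(s,\kappa),$$
*such that*
$$g_+(\theta)=M^s\tilde g(\theta/M),\qquad U_+(X)=\Delta\tilde U(\Delta^{-1}X)$$
*form a subsolution of frequency $M\varepsilon^{-4}\omega$ and duration $M(T+4/\omega)$.*

*2: The initial subsolution.* Let $\zeta(t)$ be supported in $[-1,1]$ and of Gevrey class $2$, meaning that $|\zeta^{(k)}|\le C^{k+1}(k!)^2$. Set $g_0=0$ and
$$U_0=\Gamma_0\big(\zeta(t)\sin(\lambda X^N)\big)+\lambda^{-1}\zeta'(t)\cos(\lambda X^N)\,e_2.$$
This field is divergence-free. For large $\lambda$, $(g_0,U_0)$ is a subsolution of duration $1$ and some frequency $\omega_0$.

*3: Passing to the limit.* Iterating Proposition 4.2 gives subsolutions $(g_q,U_q)$ of frequency $\omega_q=M^{(1+4\kappa)q}\omega_0$ and duration $T_q$, with $M^{-q}T_q$ bounded. Undo the rescalings by setting
$$G_q(v)=M^{-qs}g_q(M^qv),\qquad\mathcal U_q(X)=\Delta^{-q}U_q(\Delta^qX),\qquad u_q=\mathcal U_q^1.$$
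For $0\le k\le m+1$ we have
$$|(G_{q+1}-G_q)^{(k)}|\le CM^{(k-s)q},\qquad|u_{q+1}-u_q|\le CM^{-q}.$$
Hence $G_q\to G$ in $C^m$. Moreover $G\in C^s$, because
$$|G^{(m)}(v+h)-G^{(m)}(v)|\le C\sum_qM^{(m-s)q}\min\{1,M^q|h|\}\le C_M|h|^{s-m}.$$
Also $u_q\to u$ uniformly, with $u$ bounded and $u=0$ for large $|t|$. The bound on $|u-u_0|$ is independent of $\zeta$, so $u\not\equiv0$ if $\max|\zeta|$ is large.

Observe that $\Delta^{-q}A_{g_q}(M^qv)=A_{G_q}(v)\Delta^{-q}$. The matrices $A_{G_q}(u_q)$ and their inverses are uniformly bounded. Therefore (S2) and (S3) give
$$|\mathcal U_q-\gamma_{G_q}(u_q)|\le CM^{-q},\qquad|\nabla u_q|\le CM^{(s-1)q}\omega_q=C\omega_0M^{(s+4\kappa)q}.$$
The first estimate shows that $\operatorname{div}\gamma_G(u)=0$. The second gives
$$|u(X)-u(Y)|\le C\inf_q\big(M^{-q}+M^{(s+4\kappa)q}|X-Y|\big),$$
so $u\in C^\alpha$ with $\alpha=1/(1+s+4\kappa)$.

*4: Proof of Theorem 2.3.* Now let $s\ge1$ be arbitrary and $m=\lfloor s\rfloor$. Choose $s_n\in(m,m+1)$ with $s_n\ge s$ and $s_n\to s$, and let $\kappa_n\to0$. The previous steps provide fluxes $G^n\in C^s$ and solutions $u^n\in C^{\alpha_n}$, with $\alpha_n\to1/(1+s)$.

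For $c_n,c_n'>0$, the curve $\big(p(2^{-n}+c_n\theta),\,c_n'G^n(\theta)\big)$ is an affine image of $\gamma_{G^n}(\theta)$. The linear part $L_n$ of this affine map is invertible and lower triangular. Hence $2^{-n}+c_nu^n(L_n^{-1}X)$ is constant for large $|t|$, and solves the equation in which $G^n$ is replaced by $c_n'G^n((v-2^{-n})/c_n)$.

Choose $c_n$ so small that the ranges of these solutions lie compactly in disjoint open intervals. Cut off each of the new functions $c_n'G^n((v-2^{-n})/c_n)$ within its interval, keeping it unchanged on the range of the solution. Then choose $c_n'$ so that its $C^s$ norm is at most $2^{-n}$. Let $G$ be their sum, and define
$$f(v)=\big(v^2/2!,\dots,v^m/m!,\ G(v),\ 0,\dots,0\big)\in\mathbb R^d.$$
The polynomial entries are absent if $m=1$, and there are $d-m-1\ge0$ zeros. Extend the solutions independently of the additional variables, and dilate $X$. This proves Theorem 2.3. ∎

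## 5. Construction of one stage

We prove Proposition 4.2. All constants depend only on $s$ and $\kappa$.

We write $\Phi=\mathcal O(\delta)$, at a point or on a set, if there
$$|\nabla^k\Phi|\le\delta\,C^{k+1}(k!)^2\qquad\text{for all }k\ge0.$$
When $\Phi$ also depends on angles in $\mathbb T=\mathbb R/2\pi\mathbb Z$, the bound includes the angular derivatives and is uniform in the angles. The average over the angles is denoted by $\langle\cdot\rangle$.

We use the following standard facts about these Gevrey bounds.

- They are preserved by differentiation, and they multiply under products.
- A map $\mathcal O(\delta)$ composed with a map $\mathcal O(1)$ is $\mathcal O(\delta)$.
- Consequently, if $\Phi=\mathcal O(\delta)$ on a convex set containing the values of $V,V'=\mathcal O(1)$, and $V-V'=\mathcal O(\delta')$, then $\Phi(V)-\Phi(V')=\mathcal O(\delta\delta')$.
- Cutoffs and mollifiers exist in Gevrey class $2$, and the implicit function theorem holds in this class [15].

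All cutoffs below are taken in this class.

*1: Definition of the new flux.* Let $n=m+1$. Define polynomials $\psi_j$, $j\in\mathbb Z$, by
$$\psi_0(\theta)=\theta,\qquad\psi_j(\theta)=(\theta-j)+(\theta-j)^j\quad(1\le j\le m),\qquad\psi_{j+n}(\theta)=\psi_j(\theta-n).$$
For $j=1,\dots,n$ the differences $\psi_j-\psi_0$ have degrees $1,\dots,m,0$. So the polynomials $\psi_{j+1}-\psi_j$, $0\le j<n$, form a basis of the polynomials of degree at most $m$.

Let $\chi_j=\chi(\cdot-j)$ be a partition of unity with $\operatorname{supp}\chi\subset(-\frac34,\frac34)$. The function $\psi=\sum_j\chi_j\psi_j$ is $n$-periodic and vanishes on $\mathbb Z$. It satisfies $\frac34\le\psi'\le2$ within distance $\frac18$ of $\mathbb Z$.

Given a smooth scalar or vector function $h$, let $\Pi_j$, for $j\in n\mathbb Z$, be its Taylor polynomial of degree $m$ at $j$. By the basis property there is a unique choice of the remaining $\Pi_j$, and of constants $\beta_j$, such that
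$$\Pi_{j+1}-\Pi_j=\beta_j(\psi_{j+1}-\psi_j)\qquad\text{for all }j\in\mathbb Z.$$
Set $Sh=\sum_j\chi_j\Pi_j$. The operator $S$ is linear, fixes polynomials of degree at most $m$, and commutes with translations by $n\mathbb Z$. By Taylor's theorem, with constants depending only on $m$,
$$|\beta_j|\le C\|h^{(m+1)}\|_\infty,\qquad Sh-\Pi_i=\mathcal O(\|h^{(m+1)}\|_\infty)\ \text{ on }[i,i+n],\ i\in n\mathbb Z.\tag{5.1}$$

Write $h_P(\theta)=\sin(2\pi\theta/P)$, and define
$$\tilde g=S(g+h_Pe_1)+\psi e_2,\qquad\gamma_*=\sum_{k=0}^mb_kM^{-k}\gamma_{\tilde g}^{(k)}.$$
By (5.1), $\tilde g-g=\mathcal O(1)$ on $\mathbb R$. Hence for $k>m$ and large $M$,
$$|g_+^{(k)}|\le M^{s-k}C^{k+1}(k!)^2\le\varepsilon(k!)^2,$$
which is (S1) for $g_+$. Directly from the definitions,
$$\Gamma_{g_+}(M\theta)=\Delta\gamma_*(\theta),\qquad A_{g_+}(M\theta)=\Delta A_{\tilde g}(\theta)\Delta^{-1}.\tag{5.2}$$

On the interval $J_j=[j-\frac14,j+\frac54]$ we have
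$$\tilde g=\Pi_j+\psi_je_2+\chi_{j+1}(\psi_{j+1}-\psi_j)(e_2+\beta_j),$$
and $|\beta_j|\le\frac12$ since $P$ and $M$ are large. Choose $(1,\zeta_j)$ orthogonal to $e_2+\beta_j$, so that $|\zeta_j|\le1$. Then $(1,\zeta_j)\cdot\tilde g$ is a polynomial of degree at most $m$ on $J_j$. We can therefore complete $(1,\zeta_j)$ to a covector $\Xi_j$ of $\mathbb R^N$ such that
$$\Xi_j\cdot\gamma_*\ \text{is constant on }J_j,\qquad\Xi_jA_{\tilde g}=(0,\dots,0,1,\zeta_j)\ \text{on }J_j.\tag{5.3}$$

*2: Loops and correctors.* The next three lemmas are proved in § 6. The functions in the first two depend only on $m$.

**5.1. Lemma.** *There is a Gevrey function $w(\theta,r,\phi)$, for $\theta\in\mathbb R$, $|r|\le\frac1{32}$ and $\phi\in\mathbb T$, such that:*

- *$w-\theta$ is $n$-periodic in $\theta$, and $\langle\psi(w)\rangle=r$;*
- *$j-\frac18<w<j+\frac98$ when $\theta\in[j,j+1]$;*
- *$w$ does not depend on $\phi$ when $\operatorname{dist}(\theta,\mathbb Z)\le\frac14$.*

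Define
$$\Phi(\theta,r)=\big\langle\gamma_*(w(\theta,r,\cdot))\big\rangle,\qquad\Phi_0(\theta,r)=\big\langle(p,Sh_P,\psi)(w(\theta,r,\cdot))\big\rangle.$$
Then $\Phi^1=\Phi_0^1=\langle w\rangle$ and $\Phi_0^N=r$.

**5.2. Lemma.** *Let $P$ be a large multiple of $n$, and let $\rho$ be small. Write $z=(\theta,y)$, where $y\in\mathbb R^N$, $y^1=0$ and $|y|\le2\rho$. There are Gevrey functions $W(a,z,\varphi)$ and $r(a,z)$, with $\varphi=(\varphi_0,\varphi_1)\in\mathbb T^2$ and $|r|\le\frac1{64}$. They are defined for $a=1$ and all $\theta$, and also for $a\in[0,1]$ and $|\theta|\le2\rho$. They satisfy:*

- *for $a=1$, the function $W-\theta$ is $P$-periodic in $\theta$, $r=y^N$, and $\langle\Phi_0(W,r)\rangle=\Gamma_0(\theta)+A_0(\theta)y$;*
- *$\langle\Phi_0^1(W,r)\rangle=\theta$ for all $a$, and $W=0$ for $a=0$;*
- *where $|\theta-jP/2|\le P/8$, $W$ depends on $\varphi$ only through $\varphi_{j\bmod2}$.*

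Let $e$ be a unit vector, let $\lambda>0$, and let $\xi_0,\xi_1$ be covectors with $\xi_i\cdot e=1$. Put $\nu_0=1$, $\nu_1=\sqrt2$ and $D=\sum_i\nu_i\partial_{\varphi_i}$. For a vector field $K(X,\varphi)$, with $K^\circ=K-\langle K\rangle$, set
$$\mathcal BK=\sum_{k=0}^{\ell-1}(-\partial_e)^k(\lambda D)^{-k-1}K^\circ,\qquad\mathcal LK=-\operatorname{div}_X\mathcal BK-\lambda\sum_i\nu_i\,\xi_i\cdot\partial_{\varphi_i}\mathcal BK,$$
$$\mathcal CK=(\partial_e+\lambda D)\mathcal BK+(\mathcal LK)\,e.$$

**5.3. Lemma.** *The field $\mathcal CK$, evaluated at $\varphi_i=\lambda\nu_i\,\xi_i\cdot X+\mathrm{const}$, is divergence-free. If $\lambda\ge1$, and at some point $K=\mathcal O(\delta)$ and $\xi_i\cdot\partial_{\varphi_i}K=\mathcal O(\delta/\lambda)$ for $i=0,1$, then at that point*
$$\mathcal LK=\mathcal O(\delta/\lambda),\qquad\mathcal CK=K^\circ+(\mathcal LK)e+\mathcal O(\delta\lambda^{-\ell}).$$

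These operators are local in $X$. On an open set where $K$ is independent of $\varphi_i$, so are $\mathcal LK$ and $\mathcal CK$, and $\xi_i$ plays no role.

*3: Normalized coordinates.* All objects below are defined globally, but they are estimated at one point $X_0$ at a time. Let $\theta_0\in P\mathbb Z$ be closest to $U^1(X_0)$, and let $A=A_g(\theta_0)$. Let $\hat g$ be $g(\theta_0+\cdot)$ minus its Taylor polynomial of degree $m$ at $0$. Then
$$\gamma_g(\theta_0+\theta)=\gamma_g(\theta_0)+A\gamma_{\hat g}(\theta).\tag{5.4}$$
By the properties of $S$ and by periodicity, the same affine map relates the objects $\Gamma_g$, $\gamma_{\tilde g}$, $\gamma_*$, $\Phi$ built from $g$ to those built from $\hat g$.

We apply the inverse of this affine map to the values of $U$, shift $\theta$ by $\theta_0$, and use the variable $Z$ given by $X=X_0+AZ/\omega$. This preserves the equation $\operatorname{div}U=0$. Since $Ae_i=e_i$, it also preserves the operators $\mathcal L$ and $\mathcal C$ with $e\in\{e_1,e_2\}$, once $\lambda,\xi_i$ are replaced by $\lambda/\omega,\xi_iA$.

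In these coordinates $U=\mathcal O(1)$ at $Z=0$ by (S3), and $g=\mathcal O(\varepsilon)$ on bounded sets by (S1). Hence, on bounded sets,
$$A_g-A_0,\quad\Gamma_g-\Gamma_0,\quad y_g-y_0,\quad\Phi-\Phi_0\qquad\text{are }\mathcal O(\varepsilon).\tag{5.5}$$

*4: The first wave.* Let $\xi^{(j)}$ be the last row of $A_g(jP/2)^{-1}$. We use Lemma 5.3 with $e=e_2$ and $\lambda=\omega/\varepsilon$, taking
$$\xi_{j\bmod2}=\xi^{(j)}\qquad\text{on }\{|U^1-jP/2|<P/2\}.$$
In normalized coordinates, $\lambda=1/\varepsilon$ and $\xi_i=(0,\dots,0,1)+\mathcal O(\varepsilon)$.

Let $a(t)$ be a cutoff at scale $1/\omega$, equal to $1$ for $|t|\le T+1/\omega$ and to $0$ for $|t|\ge T+2/\omega$. For $V$ near $U(X)$ and $|\sigma|<\frac1{64}$, put $z=(V^1,y_g(V))$ and
$$H(a,V,\sigma,\varphi)=\Phi\big(W(a,z,\varphi),\,r(a,z)+\sigma\big),$$
$$E(a,V)=\langle H(a,V,0,\cdot)\rangle-\langle H(1,V,0,\cdot)\rangle,\qquad K=H-V-\sigma e_2-E.$$
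These are defined for $V$ in a ball of fixed radius about $U(X)$ in normalized coordinates, since $U=\Gamma_g(0)$ wherever $a\ne1$. By Lemma 5.2, $E^1=0$. Also $E=0$ where $a=1$.

If $y_g$ and $\Phi$ were replaced by $y_0$ and $\Phi_0$, Lemma 5.2 would give $K^N=0$, and $\langle K\rangle=0$ at $\sigma=0$. So (5.5) yields, as functions of all their arguments,
$$K=\mathcal O(1),\qquad\xi_i\cdot K=\mathcal O(\varepsilon),\qquad\langle K(a,V,0,\cdot)\rangle=\mathcal O(\varepsilon).\tag{5.6}$$

Define $V_k(X)$ and $\sigma_k(X,\varphi)$ by $V_0=U$, $\sigma_0=0$ and
$$K_k=K(a,V_k,\sigma_k,\varphi),\qquad V_{k+1}=U-\langle K_k\rangle,\qquad\sigma_{k+1}=\mathcal LK_k.$$
We claim that, for $1\le k\le2\ell+1$,
$$V_k-V_{k-1}=\mathcal O(\varepsilon^{k/2}),\qquad\sigma_k-\sigma_{k-1}=\mathcal O(\varepsilon^{(k+1)/2}).\tag{5.7}$$
For $k=1$ this follows from (5.6) and Lemma 5.3. Assume it up to $k$. Then
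$$K_k-K_{k-1}=\mathcal O(\varepsilon^{k/2}),\qquad\xi_i\cdot(K_k-K_{k-1})=\mathcal O(\varepsilon^{1+k/2}),$$
and Lemma 5.3 gives the estimate for $\sigma_{k+1}-\sigma_k$. Next write $K=K|_{\sigma=0}+\sigma K'$ with $K'=\mathcal O(1)$. Using the last bound in (5.6) and $\sigma_{k-1}=\mathcal O(\varepsilon)$, we get
$$V_{k+1}-V_k=\mathcal O\big(\varepsilon\cdot\varepsilon^{k/2}+\varepsilon^{(k+1)/2}\big).$$
This proves (5.7).

For large $M$ the iterates therefore stay in the domain of $K$. Where $|U^1-jP/2|<P/10$, they depend on $\varphi$ only through $\varphi_{j\bmod2}$, by induction. The other covector changes only inside these regions, so the iterates are globally defined and smooth.

Write $V,\sigma$ for the iterates of index $2\ell$, and set
$$U'=U+\mathcal CK_{2\ell}+E(a,V),\qquad\text{evaluated at }\varphi_i=\lambda\nu_i\,\xi_i\cdot X.$$
For $|t|>T$ the function $V$ depends only on $t$. Thus $E(a,V)$ is a function of $t$ with zero first component, and $\operatorname{div}U'=0$. By Lemma 5.3 and (5.7),
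$$U'=V+K_{2\ell}+\sigma e_2+E+\mathcal O(\varepsilon^\ell)=H(a,V,\sigma,\varphi)+\mathcal O(\varepsilon^\ell).$$

Pass to the variable $Y=Z/\varepsilon$, in which the phases have bounded gradients. We have found globally defined smooth functions $\bar\theta(X)$ and $\bar r(X)$, namely the two arguments of $\Phi$ in $H$, such that at $Y=0$
$$U'=\Phi(\bar\theta,\bar r)+\mathcal O(\varepsilon^\ell),\qquad\bar\theta,\ \bar r=\mathcal O(1).\tag{5.8}$$

*5: The second wave.* Let
$$\widehat K(X,\phi)=\gamma_*\big(w(\bar\theta(X),\bar r(X),\phi)\big).$$
On $\{j<\bar\theta<j+1\}$ we use Lemma 5.3 with the single angle $\phi$, the covector $\Xi_j$, the vector $e=e_1$ and $\lambda=\omega M^s\varepsilon^{-2}$. In the variable $Y$ this means $\lambda=M^s/\varepsilon$.

By Lemma 5.1, $\widehat K^\circ=0$ near $\{\bar\theta\in\mathbb Z\}$. So $U''=U'+\mathcal C\widehat K$, evaluated at $\phi=\lambda\,\Xi_j\cdot X$, is smooth and divergence-free. By (5.3), $\Xi_j\cdot\partial_\phi\widehat K=0$. Since $\langle\widehat K\rangle=\Phi(\bar\theta,\bar r)$, Lemma 5.3 and (5.8) give, as functions of $(Y,\phi)$,
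$$U''=\gamma_*(w)+\mathcal O(\varepsilon M^{-s}),\qquad w=w(\bar\theta,\bar r,\phi)=\mathcal O(1).\tag{5.9}$$

For $|t|>T+2/\omega$ we have $W=0$, so both waves are absent. There $w$ is constant, and $U''=U+E$ is a constant vector with zero first component. Since $\gamma_*^1(w)=w$, (5.9) shows that
$$U''=\gamma_*(0)+R_*,\qquad R_*^1=0,\qquad R_*=\mathcal O(\varepsilon M^{-s}).$$
Define $\tilde U=U''-\tilde a(t)R_*$, where $\tilde a$ is a cutoff equal to $0$ for $|t|\le T+3/\omega$ and to $1$ for $|t|\ge T+4/\omega$. Then $\tilde U$ is divergence-free, satisfies (5.9), and equals $\gamma_*(0)$ for $|t|\ge T+4/\omega$. In particular $|\tilde U^1-U^1|\le C$.

*6: Conclusion.* By (5.2), it only remains to check $|y_{g_+}(U_+)|<\rho$ and (S3) for $U_+$ at the point $\Delta X_0$.

Let $\theta_1$ be the value of $w$ at $X_0$, and let $A_+=A_{g_+}(M\theta_1)$. We examine $U_+$ at the points
$$\Delta X_0+\frac{\varepsilon^3}{M\omega}A_+Z',$$
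as a function of $Z'$ at $Z'=0$. By (5.2) and (5.3), the corresponding normalized variables are
$$Y=\frac{\varepsilon^2}{M}A_{\tilde g}(\theta_1)\Delta^{-1}Z',\qquad\phi=\mathrm{const}+\frac\varepsilon M\big(Z'^{\,N-1}+\zeta_jZ'^{\,N}\big).$$
The angle $\phi$ is absent if $\bar\theta(X_0)\in\mathbb Z$. Hence $M(w-\theta_1)=\mathcal O(\varepsilon)$ as a function of $Z'$.

Since $\|\Delta\|=M^s$, (5.2) and (5.9) give $A_+^{-1}\big(U_+-\Gamma_{g_+}(Mw)\big)=\mathcal O(\varepsilon)$. Identity (5.4) holds at any base point, and $g_+$ satisfies (S1). So the maps
$$\theta\mapsto A_+^{-1}\big(\Gamma_{g_+}(M\theta_1+\theta)-\Gamma_{g_+}(M\theta_1)\big),\qquad\theta\mapsto\big(A_+^{-1}A_{g_+}(M\theta_1+\theta)\big)^{\pm1}$$
are $\mathcal O(1)$ on $[-1,1]$. We conclude that
$$A_+^{-1}\big(U_+-\Gamma_{g_+}(M\theta_1)\big)=\mathcal O(\varepsilon).$$

At $Z'=0$ this gives $|U_+^1-M\theta_1|+|y_{g_+}(U_+)|\le C\varepsilon<\rho$. It also gives (S3) at frequency $M\varepsilon^{-3}\omega$, with $C^{k+1}(k!)^2$ in place of $(k!)^2$. Raising the frequency by one more factor $\varepsilon^{-1}$ removes the constant. This proves Proposition 4.2. ∎

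## 6. Auxiliary computations

**Proof of Lemma 5.1.** Let $\Theta$ be a nondecreasing cutoff, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. For a small $\delta_0>0$ set
$$w_0(\theta,\phi)=j+\Theta\Big(\frac{8(\theta-j)-4+\cos\phi}{\delta_0}\Big)\qquad\text{for }\theta\in[j,j+1].$$
Then $w_0=j$ for $|\theta-j|\le\frac14$. Moreover $w_0(\theta,\cdot)$ is integer-valued outside a set of measure at most $C\sqrt{\delta_0}$. For small $\delta_0$ it follows that
$$|\langle\psi(w_0)\rangle|<\tfrac12\cdot10^{-3},\qquad\tfrac12\le\langle\psi'(w_0+c)\rangle\le3\quad\text{for }|c|\le\tfrac18.$$
So for $|r|\le\frac1{32}$ there is a unique $c(\theta,r)\in(-\frac18,\frac18)$ with $\langle\psi(w_0+c)\rangle=r$. It is a Gevrey function, $n$-periodic in $\theta$. Take $w=w_0+c$. ∎

We record that $\bar w_0=\langle w_0\rangle$ is nondecreasing and onto $\mathbb R$, that $\bar w_0(0)=0$, and that
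$$|\Phi_0^1(\theta,0)-\bar w_0(\theta)|<10^{-3},\qquad\partial_r\Phi_0^1\ge\tfrac13.\tag{6.1}$$

**Proof of Lemma 5.2.** We first treat $a=1$. With $w=w(\theta+\tau,y^N,\cdot)$, define
$$\mathbf c(z,\tau)=\Big(\langle p(w-\theta)\rangle-(b_1,\dots,b_m),\ \langle(Sh_P)(w)\rangle\Big)-(y^1,\dots,y^{m+1})\in\mathbb R^{m+1}.$$
This function is $P$-periodic in $\theta$. Since $\Phi_0^N=r$, the identity required for $a=1$ is equivalent to $\langle\mathbf c(z,W-\theta)\rangle=0$.

*1: A law with the right barycenter.* Let $y=0$ and $\tau=P\tau'$ with $|\tau'|\le\frac12$. Divide the $k$-th component of $\mathbf c$ by $P^k$, for $k\le m$. By (5.1), and since $|w-\theta-\tau|\le2$, the result is within $C/P$ of the curve
$$\tau'\mapsto\Big(p(\tau')-\int_{-1/2}^{1/2}p,\ \ \sin2\pi(\tau'+\theta/P)\Big).$$
These curves form a compact family. Each has zero mean and linearly independent components. So if $P$ is large, and then $\rho$ is small, the function $\Lambda\cdot\mathbf c(z,\cdot)$ takes both signs on $I=[-P/2,P/2]$ for all $\Lambda\ne0$ and $|y|\le3\rho$.

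The function $\Lambda\mapsto\int_Ie^{\Lambda\cdot\mathbf c(z,\tau)}\,d\tau$ is therefore strictly convex and coercive. Its minimizer depends continuously on $z$. At the minimizer, the normalized integrand is a positive probability density $\mu_z$ on $I$ with $\int\mathbf c\,d\mu_z=0$. The matrix $\int\partial_\tau\mathbf c\otimes\partial_\tau\mathbf c\,d\mu_z$ is positive definite, uniformly in $z$.

*2: From laws to loops.* Let $\varrho(\theta)\in[0,1]$ be continuous and $P$-periodic, equal to $1$ within $P/5$ of $P\mathbb Z$ and to $0$ within $P/5$ of $P/2+P\mathbb Z$. The function
$$\varrho(\theta)\cos\varphi_0+(1-\varrho(\theta))\cos\varphi_1$$
has a law without atoms. Compose it with its own distribution function, and then with the quantile function of $\mu_z$. This gives a jointly continuous function of $(z,\varphi)$ with law $\mu_z$.

Mollify it to a uniformly close Gevrey function $W_1$. The dependence on a single angle persists for $|\theta-jP/2|\le P/8$. Consider the map
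$$\Lambda\mapsto\big\langle\mathbf c\big(z,\,W_1+\Lambda\cdot\partial_\tau\mathbf c(z,W_1)\big)\big\rangle.$$
Its value at $0$ is arbitrarily small, and its derivative at $0$ is uniformly positive definite. Its second derivatives near $0$ are bounded independently of the mollification. Hence it has a unique small zero $\Lambda(z)$, which is Gevrey and periodic in $\theta$. Set
$$W(1,z,\varphi)=\theta+W_1+\Lambda(z)\cdot\partial_\tau\mathbf c(z,W_1).$$

*3: Contracting the loops.* For $a\in[0,1]$, the numbers $c$ with
$$\big|\big\langle\bar w_0\big(aW(1,0,\cdot)+c\big)\big\rangle\big|<10^{-3}$$
form a nonempty interval, and this condition is open in $(a,c)$. The interval contains $0$ for $a=0$, and by (6.1) also for $a=1$. A partition of unity gives a Gevrey selection $c(a)$ with $c(0)=c(1)=0$. Put
$$W(a,z,\varphi)=aW(1,z,\varphi)+c(a).$$
For $z$ near $0$, (6.1) gives $|\langle\Phi_0^1(W,0)\rangle-\theta|<3\cdot10^{-3}$. So the equation $\langle\Phi_0^1(W,r)\rangle=\theta$ has a unique solution $r(a,z)$, and $|r|<9\cdot10^{-3}<\frac1{64}$. By uniqueness, $r(1,z)=y^N$. Decreasing $\rho$ concludes the proof. ∎

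**Proof of Lemma 5.3.** For $k\in\mathbb Z^2\setminus\{0\}$ we have $|k_0+\sqrt2k_1|\ge c/|k|$. By Fourier series, $D$ is invertible on smooth functions of zero mean, and
$$\sup_\varphi|D^{-1}K^\circ|\le C\sup_\varphi|\nabla_\varphi^4K|.$$
Thus $D^{-1}$ preserves bounds $\mathcal O(\delta)$, and $\mathcal B$ gains a factor $\lambda^{-1}$. Since $\mathcal B$ commutes with derivatives, the estimate on $\mathcal LK$ follows. The estimate on $\mathcal CK$ follows from the telescoping identity
$$(\partial_e+\lambda D)\mathcal BK=K^\circ-(-\partial_e)^\ell(\lambda D)^{-\ell}K^\circ.$$
Finally, let $B(X)$ be $\mathcal BK$ with the phases substituted. Then $\mathcal CK$ becomes $\partial_eB-(\operatorname{div}B)e$, which is divergence-free. ∎

## 7. A remark on the scope of the results

Let $u$ be a solution from Theorem 2.3, equal to $\bar u$ for $|t|\ge1$. It is not constant along any global characteristic that meets the open set $\{u\ne\bar u\}$. Thus the Lagrangian description of [1, 2] fails for it. It also violates the entropy inequality for $\eta=(u-\bar u)^2$. Indeed, normalizing $Q(\bar u)=0$, we have $|Q|\le C\eta$, and integration on cones would force $u\equiv\bar u$.

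The following table summarizes the results.

| Class of fluxes | Entropy equality and uniqueness in $C^\alpha$, every $d$ | Both can fail for every smaller $\alpha$ |
|---|---|---|
| $C^1$ | $\alpha\ge1/2$ | $d\ge2$ |
| $C^s$, $1<s<2$ | $\alpha\ge1/(1+s)$ | $d\ge2$ |
| $C^2$ | $\alpha\ge1/3$ | $d\ge3$ |
| $C^s$, $2<s<3$ | $\alpha\ge1/(1+s)$ | $d\ge3$ |
| $C^3$ | $\alpha\ge1/4$ | $d\ge4$ |

Sharpness refers to the whole class $C^s$, since the flux in Theorem 2.3 is constructed together with the solution. We do not determine the threshold of an individual smooth flux, such as the multidimensional Burgers flux. Nor do we decide whether Theorem 2.2 is optimal when $2\le d\le s$.
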